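\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Ques}[Thm]{Question}
\newtheorem{Ass}[Thm]{Assumption}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Not}[Thm]{Notation}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\et{\text{\'et}}

\begin{document}
\title{On the integral Hodge conjecture for varieties over $\Q$\\ with trivial canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We construct smooth projective varieties over $\Q$ with trivial canonical bundle, in every dimension $\geq 4$, for which the integral Hodge conjecture fails for one-cycles. The bound on the dimension is sharp. The failure can be made to persist modulo torsion, and every finite Abelian group occurs as a group of non-algebraic torsion classes. We also obtain a simply connected fourfold of Kodaira dimension zero with a non-algebraic torsion curve class. The obstruction comes from group actions that remain free modulo $p$.
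\end{abstract}

\noindent Let $X$ be a smooth projective complex variety of dimension $n$. The {\em integral Hodge conjecture for one-cycles} is the statement that the Hodge classes in $H_{2}(X,\Z) \cong H^{2n-2}(X,\Z)$ are generated by classes of algebraic curves. Koll\'ar \cite{Ko} showed that it fails for very general hypersurfaces of suitable degree in $\PP^{4}$, and Totaro \cite{T1} found such hypersurfaces over $\Q$. One hopes for positive results when the canonical bundle is negative or trivial. Voisin \cite{V} proved the conjecture for uniruled threefolds, and it has recently been proved for all rationally connected varieties (Hu and Wu \cite{HW}; Tian and Xu \cite{TX}). It also holds for every threefold with trivial canonical bundle, by work of Grabowski \cite{Gr}, Voisin \cite{V} and Totaro \cite{T2}.

This last theorem does not extend to all threefolds of Kodaira dimension zero. Benoist and Ottem \cite{BO} found counterexamples among products of an Enriques surface with an elliptic curve; see also Colliot-Th\'el\`ene \cite{CT} and, for bielliptic surfaces, Alexandrou \cite{Al}. Diaz \cite{D} then found simply connected counterexamples over $\Q$. These are the Kummer varieties of Abelian threefolds with ordinary reduction at $2$, and the proof combines the method of Bloch and Esnault \cite{BE} with a theorem of Colliot-Th\'el\`ene and Voisin \cite{CTV}.

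Nor does the theorem extend to higher dimension. Engel, de Gaay Fortman and Schreieder \cite{EGS} proved that the minimal curve class on a very general principally polarized Abelian variety of dimension $\geq 4$ is not algebraic. Their result gives no example over a number field, since the countably many subvarieties that it excludes might contain every algebraic point of the moduli space. To our knowledge, no counterexample for one-cycles with trivial canonical bundle has appeared over $\overline{\Q}$. Our main result supplies them in every possible dimension.

\begin{Thm}\label{main} For every $n \geq 4$, there is a smooth projective variety $X$ of dimension $n$ over $\Q$, with trivial canonical bundle, that violates the integral Hodge conjecture for one-cycles. Any one of the following can be arranged.
\begin{enumerate}[label=(\alph*)]
\item\label{inv} $X$ is the quotient of the $n$-th power of an elliptic curve by a fixed-point-free involution, and $H_{2}(X,\Z)$ contains a non-algebraic class of order $2$.
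\item\label{num} $H_{2}(X,\Z)$ contains a Hodge class that is not numerically equivalent to any algebraic one-cycle.
\item\label{cy} If $n$ is odd: $H^{i}(X,\OO_{X}) = 0$ for $0<i<n$, and $H_{2}(X,\Z)$ contains a non-algebraic torsion class.
\end{enumerate}
\end{Thm}

\noindent The examples are explicit. The simplest one produced by our method is the product of the elliptic curve $y^{2} = x^{3}-x$ with the quotient of the quintic threefold
\begin{equation}\label{quintic} x_{0}^{5}+x_{1}^{5}+x_{2}^{5}+x_{3}^{5}+x_{4}^{5} + x_{0}x_{1}x_{2}x_{3}x_{4} = 0 \end{equation}
by the cyclic permutation of the coordinates. Both factors satisfy the integral Hodge conjecture, but on the product the algebraic curve classes have index exactly $25$ (Corollary \ref{product}). In case \ref{inv}, the \'etale double cover of $X$ satisfies the conjecture for one-cycles \cite{BG}.

If the dimension is allowed to grow, there is no restriction on the non-algebraic torsion.

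\begin{Thm}\label{all} Let $\Pi$ be a finite Abelian group and $k \geq 1$. There is a smooth projective variety $X$ over $\Q$ with trivial canonical bundle and a subgroup $\Pi \subset H_{2k}(X,\Z)$ no non-zero element of which is algebraic.
\end{Thm}

\noindent The Kummer threefolds of \cite{D} have torsion-free cohomology, and Diaz asks whether his technique can also produce a non-algebraic torsion class on a simply connected threefold. By going up one dimension, we obtain such a class while keeping simple connectedness, the Kodaira dimension and the field of definition.

\begin{Thm}\label{sc} There is a simply connected smooth projective fourfold $X$ over $\Q$, of Kodaira dimension zero, with a non-algebraic class of order $5$ in $H_{2}(X,\Z)$.
\end{Thm}

\noindent As in \cite{D}, we detect $p$-torsion by reducing modulo $p$. However, instead of showing that an unramified class is non-zero, we show that a class of degree $2$ vanishes on every curve. As in \cite{Ko}, this is done by specializing the curve. If a class with $\Z/p$ coefficients extends to a proper $p$-adic model, it vanishes on the specialization, because a proper curve in characteristic $p$ has no $H^{2}$ with $\Z/p$ coefficients. Such classes arise from free actions of $p$-groups in characteristic $p$, of the kind introduced by Igusa \cite{Ig} and Serre \cite{Se}. We take the idea of multiplying by an elliptic curve from \cite{BO}, and the use of a dihedral involution to kill a fundamental group of order $5$ from Barlow \cite{Ba}.

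The method falls short in two natural cases. We have not obtained a threefold in Theorem \ref{sc}, and we do not answer the following question (see Remark \ref{abelian}).

\begin{Ques}\label{ques} Does the integral Hodge conjecture fail for some Abelian variety defined over a number field?
\end{Ques}

\noindent Section 1 collects some standard facts. Section 2 contains the obstruction and the basic free action. In Section 3, we prove Theorem \ref{main}\ref{num} and Theorem \ref{sc}. In Section 4, we apply the obstruction to arbitrary flat manifolds and deduce the remaining statements.

\subsection*{Notation} A variety over a subfield of $\C$ is regarded as a complex variety, and algebraic cycles are always taken over $\C$. We write $H_{j}(X)$ for singular homology with integer coefficients, and use the same notation for groups. For $X$ smooth and projective, a class in $H_{2k}(X)$ is {\em Hodge} if its Poincar\'e dual is; in particular, torsion classes are Hodge. We let $Z_{2k}(X)$ be the group of Hodge classes in $H_{2k}(X)$ modulo algebraic classes.

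\section{Preliminaries}

We begin with a classical vanishing statement (\cite{SGA4}, Exp.\ X, \S 5).

\begin{Lem}\label{AS} Let $W$ be a proper scheme of dimension $\leq k$ over an algebraically closed field of characteristic $p$. Then $H^{j}_{\et}(W,\Z/p^{r}) = 0$ for all $j>k$ and $r \geq 1$.
\end{Lem}
\begin{proof} By induction on $r$, we may assume that $r=1$. The spaces $H^{j}(W,\OO_{W})$ are finite-dimensional, so $F-1$ is surjective on them, where $F$ is the Frobenius. The Artin--Schreier sequence therefore embeds $H^{j}_{\et}(W,\Z/p)$ in $H^{j}(W,\OO_{W})$, which vanishes for $j>k$.
\end{proof}

\noindent Let $Q$ be a finite group and $A$ a finite Abelian group with trivial action. An \'etale $Q$-torsor over a scheme $X$ gives a homomorphism
\begin{equation}\label{char} H^{j}(Q,A) \to H^{j}_{\et}(X,A), \end{equation}
which is compatible with pull-back. If $X$ is a complex variety, the comparison theorem identifies (\ref{char}) with pull-back along the classifying map $X(\C) \to BQ$. We denote the map on homology by
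\[ \kappa: H_{j}(X) \to H_{j}(Q). \]

Two commuting elements $a,b \in \pi_{1}(X)$ are the images of the generators under some continuous map $S^{1}\times S^{1} \to X$. We call the image $\beta \in H_{2}(X)$ of the fundamental class a {\em torus class} for $(a,b)$. If $\alpha \in H^{2}(Q,A)$ is the class of a central extension of $Q$ by $A$, then
\begin{equation}\label{comm} \langle \alpha, \kappa(\beta) \rangle = \pm [\tilde{a},\tilde{b}] \in A, \end{equation}
where $\tilde{a},\tilde{b}$ are lifts to the extension of the images of $a,b$ in $Q$.

\begin{Rem}\label{perm} Let $X$ and $X'$ be smooth and projective. The projection $X\times X' \to X$ is a retraction of the inclusion of $X \times \{x'\}$. Hence a non-algebraic Hodge class on $X$ stays non-algebraic on $X \times X'$, and the same is true modulo numerical equivalence.

In particular, suppose that $X$ is defined over a number field $L \subset \C$. Its Weil restriction to $\Q$ becomes, over $\C$, the product of the conjugates of $X$. It inherits the non-algebraic classes of $X$, and its canonical bundle is trivial if that of $X$ is.
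\end{Rem}

\section{Main strategy}

\subsection{Actions that are free at $p$}

\begin{Def} Let a finite group $Q$ act on a smooth projective complex variety $Y$. The action is {\em free at $p$} if there exist an isomorphism $\C \cong \overline{\Q}_{p}$, a finite extension $K \subset \overline{\Q}_{p}$ of $\Q_{p}$ with ring of integers $R$, and a projective $R$-scheme $\mathcal{Y}$ with an action of $Q$, such that:
\begin{enumerate}[label=(\roman*)]
\item $\mathcal{Y}\otimes_{R}\C \cong Y$, compatibly with the actions;
\item $Q$ acts freely on the set $\mathcal{Y}(\overline{\F}_{p})$.
\end{enumerate}
\end{Def}

\noindent The special fiber may have arbitrary singularities. The fixed scheme of an element $g \neq 1$ is proper over $R$ and has empty special fiber, so it is empty. Hence $\mathcal{X} = \mathcal{Y}/Q$ is projective over $R$ and $\mathcal{Y} \to \mathcal{X}$ is an \'etale $Q$-torsor (\cite{SGA1}, Exp.\ V). In particular, $Q$ acts freely on $Y$, and $X = Y/Q = \mathcal{X}\otimes_{R}\C$ is smooth.

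When $Y$ and the action are defined over a number field, any place above $p$ may be used, since an embedding $\overline{\Q} \to \overline{\Q}_{p}$ extends to an isomorphism $\C \cong \overline{\Q}_{p}$.

\begin{Thm}\label{obs} Suppose that the action of $Q$ on $Y$ is free at $p$, and let $X = Y/Q$. Let $k \geq 1$ and let $\beta \in H_{2k}(X)$ be algebraic. Then
\[ \langle \alpha, \kappa(\beta)\rangle = 0 \quad \text{for all } r \geq 1 \text{ and } \alpha \in H^{2k}(Q,\Z/p^{r}). \]
Equivalently, $\kappa(\beta) \in H_{2k}(Q)$ has order prime to $p$.
\end{Thm}
\begin{proof} We may assume that $\beta$ is the class of an irreducible subvariety $W \subset X$ of dimension $k$. After enlarging $K$, we may also assume that $W$ is defined over $K$. Let $\mathcal{W} \subset \mathcal{X}$ be its closure. This is proper and flat over $R$, so its geometric special fiber $W_{0}$ has dimension $k$. Let $R^{sh} \subset \overline{\Q}_{p}$ be the strict henselization of $R$. Since $2k>k$, proper base change and Lemma \ref{AS} give
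\[ H^{2k}_{\et}(\mathcal{W}\otimes_{R} R^{sh},\Z/p^{r}) \cong H^{2k}_{\et}(W_{0},\Z/p^{r}) = 0. \]
The torsor $Y \to X$ extends over $\mathcal{X}$, so the map $H^{2k}(Q,\Z/p^{r}) \to H^{2k}_{\et}(W,\Z/p^{r})$ factors through this group. Thus $\alpha$ pulls back to zero on $W(\C)$, and in particular it vanishes on the fundamental class.

The last assertion follows from the universal coefficient theorem, as $H_{2k}(Q)$ is finite.
\end{proof}

\begin{Cor}\label{torus} Suppose that $Q = (\Z/p)^{2}$ and that its action on $Y$ is free at $p$. Let $a,b \in \pi_{1}(Y/Q)$ be commuting elements whose images generate $Q$. Then no torus class for $(a,b)$ is algebraic.
\end{Cor}
\begin{proof} Let $\chi_{1},\chi_{2} \in H^{1}(Q,\Z/p)$ be the basis dual to the images of $a,b$. The class $\chi_{1}\cup\chi_{2}$ pulls back to a generator of $H^{2}(S^{1}\times S^{1},\Z/p)$. Now apply Theorem \ref{obs}.
\end{proof}

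\noindent To get counterexamples, we need the torus class to be Hodge. This fails for a product of two elliptic curves on which $Q$ acts by translations. It holds whenever $H^{2}(Y,\OO_{Y}) = 0$, since every class in $H_{2}(Y/Q)$ is then Hodge.

\subsection{A Godeaux quintic}

\begin{Not}\label{not} Let $V \subset \PP^{4}_{\Q}$ be the quintic (\ref{quintic}), with the coordinates indexed by $\Z/5$. Fix a primitive fifth root of unity $\zeta$. The linear maps
\[ \sigma: (x_{i}) \mapsto (x_{i+1}), \qquad \tau: (x_{i}) \mapsto (\zeta^{i}x_{i}), \qquad s_{c}: (x_{i}) \mapsto (x_{ci}) \quad (c \in (\Z/5)^{\times}) \]
preserve the polynomial in (\ref{quintic}). We set $Z = V/\langle\sigma\rangle$.
\end{Not}

\begin{Lem}\label{god} The threefold $V$ is smooth, and the action of $\langle \sigma \rangle$ on it is free at $5$. Both $\sigma$ and $\tau$ preserve a nowhere vanishing $3$-form on $V$. In particular, $Z$ is a smooth threefold over $\Q$ with trivial canonical bundle and $\pi_{1}(Z) = \Z/5$.
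\end{Lem}
\begin{proof} Put $P = x_{0}x_{1}x_{2}x_{3}x_{4}$. At a singular point we would have $5x_{i}^{5} = -P$ for all $i$. Multiplying these equations gives $5^{5}P^{5} = -P^{5}$. Hence $P=0$ and all the $x_{i}$ vanish, which is absurd.

Equation (\ref{quintic}) also defines a model over $\Z_{5}$. In characteristic $5$, the only eigenvalue of $\sigma$ is $1$, so its only fixed point in $\PP^{4}(\overline{\F}_{5})$ is $(1:1:1:1:1)$. The quintic takes the value $6 \neq 0$ there. Since $\sigma$ has prime order, the action is free at $5$.

Finally, $\sigma$ and $\tau$ have determinant $1$ and fix the equation, so they preserve the Poincar\'e residue form. By the Lefschetz hyperplane theorem, $V$ is simply connected.
\end{proof}

\noindent We also need the analogous statement for elliptic curves.

\begin{Lem}\label{ell} Let $B$ be an elliptic curve over a number field with good ordinary reduction at a place above $p$. Then $B \cong E/\langle t \rangle$ over $\overline{\Q}$, where $t$ is a point of order $p$ on an elliptic curve $E$, and the translation action of $\langle t \rangle$ is free at $p$.
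\end{Lem}
\begin{proof} The kernel $C$ of reduction on $B[p]$ has order $p$. Put $E = B/C$ and let $t$ generate $B[p]/C$, so that $E/\langle t\rangle \cong B$. The isogeny $B \to E$ is injective on the points of the special fiber, so $t$ has non-zero reduction.
\end{proof}

\section{Application to the integral Hodge conjecture}

We keep Notation \ref{not} and start with torsion classes.

\begin{Cor}\label{product} Let $B$ be an elliptic curve over $\Q$ with good ordinary reduction at $5$. Then the subgroup
\[ H_{1}(Z)\otimes H_{1}(B) \cong (\Z/5)^{2} \]
of $H_{2}(Z\times B)$ contains a non-algebraic class. If $B$ has no rational $5$-isogeny, then $Z_{2}(Z\times B) \cong (\Z/5)^{2}$.
\end{Cor}
\begin{proof} Write $B = E/\langle t \rangle$ as in Lemma \ref{ell}. Then $Z \times B$ is the quotient of $V\times E$ by $\langle\sigma\rangle\times\langle t\rangle$, and this action is free at $5$. Let $a$ generate $\pi_{1}(Z)$ and let $b \in \pi_{1}(B)$ map to $t$. The cross product $a \times b$ is a torus class for $(a,b)$, so it is not algebraic by Corollary \ref{torus}.

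For the second statement, the K\"unneth formula gives
\[ H_{2}(Z\times B) = H_{2}(Z) \oplus \big(H_{1}(Z)\otimes H_{1}(B)\big) \oplus H_{2}(B). \]
The first summand is algebraic by Voisin's theorem for Calabi--Yau threefolds \cite{V}, and so is the third. In $5$-adic \'etale homology, the middle summand is the Galois module $B[5]$, which is irreducible by assumption. Every algebraic class is the class of a cycle over $\overline{\Q}$, so the algebraic classes in this summand form a Galois submodule. We have seen that it is a proper submodule, and hence it is zero.
\end{proof}

\noindent The curve $y^{2} = x^{3}-x$ satisfies both assumptions.

\begin{Rem} Corollary \ref{torus} applies in the same way to $V \times V$. Thus the sixfold $Z\times Z$, which has trivial canonical bundle and finite fundamental group, has a non-algebraic curve class of order $5$.
\end{Rem}

\noindent To obtain a failure modulo torsion, we twist the product so that the obstructing class becomes the Chern class of a line bundle.

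\begin{proof}[Proof of Theorem \ref{main}\ref{num}] By Remark \ref{perm}, it suffices to treat $n=4$ and then multiply by a power of an elliptic curve. Let $E$ be the curve $y^{2}+y = x^{3}-x^{2}$ of conductor $11$, and let $t=(0,0)$. This point has order $5$ and non-zero reduction modulo $5$. The maps $\sigma$ and $\tau$ commute on $\PP^{4}$, so
\[ (v,z) \mapsto (\sigma v, z) \qquad \text{and} \qquad (v,z) \mapsto (\tau v, z+t) \]
generate a group $Q \cong (\Z/5)^{2}$ acting on $V\times E$. The action extends to the evident model over $\Z_{5}[\zeta]$. On the special fiber, the non-trivial powers of the first generator have no fixed points by Lemma \ref{god}, and every other non-trivial element translates $E$ by a non-zero point. So the action is free at $5$. The quotient $X = (V\times E)/Q$ has trivial canonical bundle by Lemma \ref{god}, and $H^{2}(X,\OO_{X})=0$.

We next descend $X$ to $\Q$. The element $c \in (\Z/5)^{\times} = \mathrm{Gal}(\Q(\zeta)/\Q)$ fixes $\sigma$ and sends $\tau$ to $\tau^{c}$. On the other hand, $s_{c}$ normalizes $\langle\sigma\rangle$ and satisfies $s_{c}^{-1}\tau^{c}s_{c} = \tau$. Let $V'$ be the form of $V$ obtained by twisting the Galois action by $c \mapsto s_{c}^{-1}$. On $V'$, the automorphism $\tau$ is defined over $\Q$ and the group $\langle\sigma\rangle$ is Galois-stable. Since $t$ is rational, $Q$ is a Galois-stable group of automorphisms of $V'\times E$, and the quotient is a model of $X$ over $\Q$.

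Let $H \subset SL_{5}(\C)$ be the group generated by the matrices $\sigma$ and $\tau$. Their commutator generates the group $\mu_{5}$ of scalars, so $H$ is a central extension of $Q$ by $\mu_{5}$. Denote its class by $\alpha \in H^{2}(Q,\mu_{5})$. We claim that the image of $\alpha$ in $H^{2}(X,\mu_{5})$ is the first Chern class modulo $5$ of a line bundle $L$.

Indeed, let $\widetilde{H} = \C^{\times}\cdot H \subset GL_{5}(\C)$, so that $\widetilde{H}/\C^{\times} = Q$. The complement of the zero section in the line bundle $\OO(-1)$ on $V\times E$ is a principal $\widetilde{H}$-bundle over $X$. Let $L$ be the line bundle associated to the character $\det$ of $\widetilde{H}$. The multiplication map $\C^{\times}\times H \to \widetilde{H}$ is a central extension by $\mu_{5}$. Its first projection identifies it with the pull-back, along $\det$, of the fifth power map of $\C^{\times}$. Its second projection identifies it, up to sign, with the pull-back of $H \to Q$. So the two classes agree up to sign on $X$, and the claim follows after replacing $L$ by its dual if necessary.

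By Theorem \ref{obs}, the degree of $L$ on every curve in $X$ is divisible by $5$. On the other hand, the deck group of the universal cover $V\times\C \to X$ is
\[ \pi_{1}(X) \cong \langle \sigma\rangle \times \pi_{1}(E/\langle t\rangle), \]
which is Abelian. Let $\beta$ be a torus class for a pair of lifts of the two generators of $Q$. By (\ref{comm}), $\langle c_{1}(L),\beta\rangle$ is prime to $5$. Hence $\beta$ is not numerically equivalent to an algebraic cycle. It is a Hodge class because $H^{2}(X,\OO_{X})=0$.
\end{proof}

\noindent The same obstruction restricts the degrees of multisections, even in a family without singular fibers.

\begin{Cor} There is a smooth projective morphism $X \to B$ onto an elliptic curve, with simply connected fibers and with $K_{X}$ trivial, which has a continuous section whose class is Hodge, but for which every algebraic multisection has degree divisible by $5$.
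\end{Cor}
\begin{proof} Let $E$ be as in the previous proof. Let $Q = \langle\sigma\rangle^{2}$ act on $V\times V$ factor by factor, and on $E$ through an isomorphism $Q \cong E[5]$. The diagonal action on $V\times V\times E$ is free at $5$ by Lemma \ref{god}. Let $X$ be the quotient and $B = E/Q$. The fiber $V\times V$ is simply connected, so there is a continuous section, and its class is Hodge since $H^{2}(X,\OO_{X})=0$. If $\chi_{1},\chi_{2}$ is a basis of $H^{1}(Q,\Z/5)$, then the image of $\chi_{1}\cup\chi_{2}$ on $X$ is the pull-back of a generator of $H^{2}(B,\Z/5)$. The result follows from Theorem \ref{obs}.
\end{proof}

\noindent Finally, we apply the Kummer construction to the fourfold of Corollary \ref{product}. This kills the fundamental group but preserves the torsion class.

\begin{proof}[Proof of Theorem \ref{sc}] Let $W = Z\times B$ be as in Corollary \ref{product}, and let $\beta \in H_{1}(Z)\otimes H_{1}(B)$ be non-algebraic. The involution $s = s_{-1}$ satisfies $s\sigma s = \sigma^{-1}$. So it descends to $Z$ and acts by $-1$ on $H_{1}(Z)$. Hence the involution $\iota = (s,-1)$ of $W$ fixes $\beta$.

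The fixed locus of $s$ in $\PP^{4}$ consists of the plane $x_{1}=x_{4},\ x_{2}=x_{3}$, which meets $V$ in a curve, and the line $\{(0:u:v:-v:-u)\}$, which lies in $V$. The five involutions $\sigma^{j}s$ are conjugate under $\langle\sigma\rangle$. It follows that the fixed locus of $\iota$ on $W$ is a non-empty disjoint union of smooth curves. Let $\rho: \widetilde{W} \to W$ be its blow-up, with exceptional divisor $D$. Then $\iota$ lifts to $\widetilde{W}$ with fixed locus $D$, and $X = \widetilde{W}/\iota$ is a smooth projective fourfold over $\Q$. Let $\pi: \widetilde{W} \to X$ be the quotient map. We have
\[ 2D = K_{\widetilde{W}} = \pi^{*}K_{X}+D. \]
So $\pi^{*}K_{X} = D$ is effective and $\rho$-exceptional, and $X$ has Kodaira dimension zero.

Write $B = \C/\Omega$. The universal cover $U$ of $\widetilde{W}$ is a blow-up of $V\times\C$. The variety $X$ is the quotient of $U$ by the group consisting of the lifts of the maps
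\[ (v,z) \mapsto (\sigma^{j}v, \omega+z) \quad\text{and}\quad (v,z) \mapsto (\sigma^{j}s v, \omega-z) \qquad (j \in \Z/5,\ \omega \in \Omega). \]
The maps of the second kind generate this group. Each of them has a fixed point on $V\times\C$, and hence on $U$. By Armstrong's theorem \cite{Ar}, $\pi_{1}(X)$ is the quotient of the group by the subgroup generated by the elements with fixed points. Thus $X$ is simply connected.

Now view $\beta$ as an element of $H^{6}(W,\Z)$. The map $\pi^{*}$ identifies $H^{6}(X,\Z[1/2])$ with the $\iota$-invariants in $H^{6}(\widetilde{W},\Z[1/2])$. So there is a class $\xi \in H^{6}(X,\Z)$ of order $5$ with $\pi^{*}\xi = \rho^{*}\beta$. If $\xi$ were algebraic, then $\beta = \rho_{*}\pi^{*}\xi$ would be algebraic as well.
\end{proof}

\section{A generalization to flat manifolds}

We now show that the torsion in the even homology of any flat Riemannian manifold gives non-algebraic classes on a free quotient of an Abelian variety.

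Let $M$ be a closed connected flat manifold of dimension $n$. By Bieberbach's theorem (see \cite{Ch}), $M = \Lambda_{\R}/\Gamma$, where $\Gamma$ is a group of affine maps acting freely, its translation subgroup $\Lambda$ is a lattice of rank $n$, and $G = \Gamma/\Lambda$ is a finite subgroup of $GL(\Lambda)$. We write $(v,g)$ for the map $x \mapsto gx+v$. After a change of origin, all the vectors $v$ that occur in $\Gamma$ lie in $|G|^{-1}\Lambda$. We fix any integer $N \geq 2$ that is divisible by every prime factor of $|G|$ and for which all these vectors lie in $N^{-1}\Lambda$.

\begin{Lem}\label{good} There is a power $m$ of $N$ such that $H_{j}(\Gamma) \to H_{j}(\Gamma/m\Lambda)$ is injective on the torsion subgroup for every $j$.
\end{Lem}
\begin{proof} The group $H_{j}(\Gamma)\otimes\Z[1/N]$ is a direct summand of $\wedge^{j}\Lambda\otimes\Z[1/N]$, so the torsion of $H_{j}(\Gamma)$ is killed by a power of $N$. Since $H_{*}(\Gamma) = H_{*}(M)$ is finitely generated, there is an $r$ such that each of the finitely many non-zero torsion classes is detected by a class in $H^{*}(\Gamma,A)$, where $A = \Z/N^{r}$.

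It remains to show that every such class comes from some $\Gamma/m\Lambda$. Consider the Hochschild--Serre spectral sequences
\[ H^{a}(\Gamma/m\Lambda, H^{b}(m\Lambda,A)) \Rightarrow H^{a+b}(\Gamma,A). \]
For $b>0$, the restriction $H^{b}(m\Lambda,A) \to H^{b}(N^{r}m\Lambda,A)$ is zero. Passing to the limit over the powers $m$ of $N$, we obtain $\varinjlim H^{j}(\Gamma/m\Lambda,A) \cong H^{j}(\Gamma,A)$.
\end{proof}

\begin{Ass}\label{ass} $E$ is an elliptic curve over a number field $L \subset \C$, and $t \in E(L)$ is a point of order $N$. For every prime $p \mid N$, we are given a place of $\overline{\Q}$ above $p$ at which $E$ has good reduction and $t$ reduces to a point of order $N$.
\end{Ass}

\noindent The reduction at these places is then ordinary. Such pairs exist for every $N$. Indeed, the Chinese remainder theorem gives a curve over $\Q$ that is ordinary at each $p \mid N$, and one takes the $p$-primary part of $t$ to generate a complement of the kernel of reduction.

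We let $(v,g) \in \Gamma$ act on the Abelian variety $\Lambda\otimes E \cong E^{n}$ by
\begin{equation}\label{action} x \mapsto gx + (Nv)\otimes t. \end{equation}
The subgroup $\Lambda$ acts trivially, so $X = (\Lambda\otimes E)/G$ is a projective variety over $L$.

\begin{Thm}\label{flat} Under Assumption \ref{ass}, the group $G$ acts freely on $\Lambda \otimes E$, and $K_{X}$ is trivial if $M$ is orientable. There is a continuous map $i: M \to X$ with the following property: for every $k \geq 1$ and every non-zero torsion class $\gamma \in H_{2k}(M)$, the torsion class $i_{*}\gamma$ is not algebraic.
\end{Thm}
\begin{proof} Let $m$ be as in Lemma \ref{good}, and put $Q = \Gamma/m\Lambda$.

{\em Step 1: a uniformization of $E$.} For $p \mid N$, let $C_{p} \subset E[Nm]$ be the kernel of reduction at the given place above $p$. It is cyclic, and its order is the largest power of $p$ dividing $Nm$. Let $w$ generate $\bigoplus_{p} C_{p}$, and choose $u$ with $mu = t$. Every prime factor of $m$ divides $N$, so $u$ reduces to a point of order $Nm$ at each of the given places. Hence $u,w$ is a basis of $E[Nm]$. The map $SL_{2}(\Z) \to SL_{2}(\Z/Nm)$ is surjective. So, after multiplying $w$ by a unit, we can write
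\[ E(\C) = \C/(\Z+\Z\omega), \qquad u = \frac{1}{Nm}, \qquad w = \frac{\omega}{Nm}, \qquad t = \frac{1}{N}. \]

The action (\ref{action}) is now induced by the affine action of $\Gamma$ on $\Lambda_{\C} = \Lambda_{\R}\oplus\omega\Lambda_{\R}$, and
\[ X = \Lambda_{\C}/(\omega\Lambda\rtimes\Gamma). \]
Since $\Gamma$ acts freely on $\Lambda_{\R}$, the group $G$ acts freely on $\Lambda\otimes E$. If $M$ is orientable, then $G \subset SL(\Lambda)$ preserves a holomorphic volume form, so $K_{X}$ is trivial. The inclusion of $\Lambda_{\R}$ and the projection onto it induce maps
\[ i: M \to X, \qquad f: X \to M, \qquad f\circ i = \mathrm{id}. \]

{\em Step 2: a $Q$-cover.} Let $E' = \C/(m\Z+\Z\omega)$, and let $t' \in E'$ be the point $1/N$, which has order $Nm$. The group $Q$ acts on $Y = \Lambda\otimes E'$ by formula (\ref{action}), with $t'$ in place of $t$. We have $Y/Q = X$, and this cover is the pull-back along $f$ of the cover $\Lambda_{\R}/m\Lambda \to M$.

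Fix $p \mid N$. The isogeny $\varphi: E \to E'$, $z \mapsto mz$, has kernel $\langle Nw\rangle$ and sends $u$ to $t'$. In particular, $E'$ is defined over a number field and has good reduction at the given place above $p$. The $p$-primary part of $\ker\varphi$ lies in $C_{p}$, so the reduction of $\varphi$ is injective on points of $p$-power order. It follows that the $p$-primary part of $t'$ keeps its order on reduction. The same holds for the prime-to-$p$ part, on which reduction is injective. Thus the reduction $\bar{t}'$ has order $Nm$.

{\em Step 3: the action of $Q$ on $Y$ is free at $p$.} The action extends to the Abelian scheme $\Lambda\otimes\mathcal{E}'$, where $\mathcal{E}'$ is the good model of $E'$. Suppose that $(v,g) \in \Gamma$ fixes a geometric point $x$ of the special fiber, so that
\[ (g-1)x + (Nv)\otimes\bar{t}' = 0. \]
Let $\lambda: \Lambda \to \Z$ be any $g$-invariant linear form. Applying $\lambda\otimes 1$ gives $\lambda(Nv)\,\bar{t}' = 0$, and hence $\lambda(v) \in m\Z$ by Step 2. These forms make up the dual of the free Abelian group $\Lambda/(\Lambda\cap(g-1)\Lambda_{\Q})$. We deduce that
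\[ v = m\mu + (g-1)y \qquad \text{for some } \mu \in \Lambda,\ y \in \Lambda_{\Q}. \]
The element $(v-m\mu,g)$ of $\Gamma$ then fixes the point $-y \in \Lambda_{\R}$, so it is the identity. Therefore $(v,g) \in m\Lambda$, as required.

{\em Step 4: conclusion.} Suppose that $i_{*}\gamma$ is algebraic. Every prime dividing $|Q|$ divides $N$, so Step 3 and Theorem \ref{obs} give $\kappa(i_{*}\gamma)=0$. By Step 2, $\kappa(i_{*}\gamma)$ is the image of $f_{*}i_{*}\gamma = \gamma$ under the map $H_{2k}(\Gamma) \to H_{2k}(Q)$. Lemma \ref{good} now shows that $\gamma=0$.
\end{proof}

\noindent The group $H_{2}(M)$ is torsion-free when $M$ is orientable of dimension $3$, in agreement with the theorem of \cite{T2}. This is no longer so in higher dimension.

\begin{proof}[Proof of Theorem \ref{main}\ref{inv} and \ref{cy}] We apply Theorem \ref{flat} with $N=2$, $\Lambda = \Z^{n}$ and
\[ E: \ y^{2}+xy = x^{3}+4x^{2}+x, \qquad t = (0,0). \]
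The discriminant is $225$, and $t$ is a point of order $2$ with non-zero reduction modulo $2$. So Assumption \ref{ass} holds with $L=\Q$.

For \ref{inv}, let $\Gamma$ be generated by $\Z^{n}$ and
\[ (x_{1},\ldots,x_{n}) \mapsto (-x_{1},-x_{2},x_{3}+\tfrac{1}{2},x_{4},\ldots,x_{n}). \]
Then $M = M_{0}\times(S^{1})^{n-3}$, where $M_{0}$ is the mapping torus of $-1$ on a $2$-torus. This manifold is orientable, and $H_{1}(M_{0}) = \Z\oplus(\Z/2)^{2}$. Since $n \geq 4$, the K\"unneth formula gives a class of order $2$ in $H_{2}(M)$.

For \ref{cy}, we have $n \geq 5$ odd, and we use a Hantzsche--Wendt manifold (see \cite{MR}). For $1 \leq i \leq n-1$, let $g_{i}$ be the diagonal matrix with entry $1$ in position $i$ and $-1$ elsewhere. Let $\Gamma$ be generated by $\Z^{n}$ and the maps $\gamma_{i} = (\frac{1}{2}(e_{i}+e_{i+1}), g_{i})$. On $\R^{n}/\Z^{n}$, the $\gamma_{i}$ are commuting involutions. For a non-empty subset $S \subset \{1,\ldots,n-1\}$, the product $\prod_{i \in S}\gamma_{i}$ acts by $x_{j} \mapsto x_{j}+\frac{1}{2}$ on the coordinate with index
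\[ j = \begin{cases} \min S & \text{if } |S| \text{ is odd,}\\ 1+\max S & \text{if } |S| \text{ is even.}\end{cases} \]
So $\Gamma$ acts freely. The $g_{i}$ form a basis of the group $G \cong (\Z/2)^{n-1}$ of diagonal matrices with entries $\pm 1$ and determinant $1$. This group has no invariants in $\wedge^{i}\R^{n}$ for $0<i<n$. Hence $H^{i}(X,\OO_{X})=0$ in this range, and $H_{1}(M)$ and $H_{2}(M)$ are finite.

It remains to show that $H_{2}(M) \neq 0$. Write $h^{i}(-)$ for $\dim H^{i}(-,\F_{2})$, and consider the exact sequence
\[ 0 \to H^{1}(G,\F_{2}) \to H^{1}(\Gamma,\F_{2}) \to H^{1}(\Lambda,\F_{2})^{G} \to H^{2}(G,\F_{2}) \to H^{2}(\Gamma,\F_{2}). \]
It gives
\[ h^{2}(\Gamma)-h^{1}(\Gamma) \geq h^{2}(G)-h^{1}(G)-n = \binom{n}{2}-(n-1)-n, \]
which is positive for $n \geq 5$. Since $H_{1}(M)$ is finite, the universal coefficient theorem shows that the left-hand side is $\dim H_{2}(M)\otimes\F_{2}$.
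\end{proof}

\begin{proof}[Proof of Theorem \ref{all}] For $q \geq 2$, let $I = \Z[x]/(1+x+\cdots+x^{q-1})$. Multiplication by $x$ on $I\oplus I$ has finite order and determinant $1$, and its group of coinvariants is $(\Z/q)^{2}$. Its mapping torus on $(I\oplus I)\otimes\R/\Z$ is therefore an orientable flat manifold $M_{q}$ with $H_{1}(M_{q}) = \Z\oplus(\Z/q)^{2}$.

Write $\Pi = \bigoplus_{j}\Z/q_{j}$ and put $M = (S^{1})^{2k-1}\times\prod_{j}M_{q_{j}}$. Then $\Pi$ embeds in $H_{2k}(M)$ by the K\"unneth formula. Theorem \ref{flat} gives the required variety over a number field, and Remark \ref{perm} gives one over $\Q$.
\end{proof}

\begin{Rem}\label{abelian} When $M$ is a torus, $X$ is an Abelian variety and Theorem \ref{flat} says nothing. More generally, let $A$ be an Abelian variety with good reduction $A_{0}$. The covers that are \'etale over its smooth model detect, at $p$, only the image of a curve class in $\wedge^{2}T_{p}(A_{0})$, where $T_{p}(A_{0})$ is the $p$-adic Tate module of the points of $A_{0}$. This group is torsion-free, so it cannot distinguish a Hodge class from its algebraic multiples. Question \ref{ques} seems to require a different idea.
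\end{Rem}

\end{document}
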